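# The Complemented Subspaces of $c_0(\ell_r)$ and $\ell_1(\ell_r)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine up to isomorphism all of the complemented subspaces of $c_0(\ell_r)$ and $\ell_1(\ell_r)$. For $1<r<\infty$, $r\neq 2$, each of these spaces has eight infinite dimensional complemented subspaces, while $c_0(\ell_1)$ and $\ell_1(c_0)$ have six. In particular every complemented subspace has an unconditional basis.

## 0. Introduction

Pełczyński [P] classified the complemented subspaces of $\ell_r$ and $c_0$, and Edelstein and Wojtaszczyk [EW] did the same for finite sums of these spaces. The next case is an infinite sum of one sequence space in the sense of another. There the known classifications depend on the summands being Hilbert spaces. Odell [O] treated $\ell_p(\ell_2)$, $1<p<\infty$, and Bourgain, Casazza, Lindenstrauss and Tzafriri [BCLT] treated the $c_0$ and $\ell_1$ sums of Hilbert spaces. For $c_0(\ell_1)$ and $\ell_1(c_0)$, the memoir [BCLT] identifies the complemented subspaces which have an unconditional basis. The operator algebras of $(\sum\ell_1^n)_{c_0}$ and of its dual were later shown to have unique maximal ideals in [LOSZ] and [Le], but these results do not identify the ranges of the projections in those ideals. As far as we know, without the assumption of a basis the classification problem for $c_0(\ell_r)$ and $\ell_1(\ell_r)$ has remained open for every $r\ne2$. Theorem 4.2 solves it for all $r$.

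We need some notation. Scalars are real. The letter $D$ stands for $c_0$ or $\ell_1$, and $1\le r\le\infty$. When $r=\infty$ the infinite dimensional space $\ell_r$ is to be read as $c_0$, and we always assume that $\ell_r\neq D$. Put
$$Z_r=\Big(\sum \ell_r\Big)_D,\qquad G_r=\Big(\sum_{n}\ell_r^n\Big)_D .$$
In any direct sum $Q_j$ is the projection onto the $j$th summand, $z_j=Q_jz$, and $\Pi_n=Q_1+\dots+Q_n$, with $\Pi_0=0$. An operator $T$ *$C$-preserves* a space $E$ if $BTA=I_E$ for some $A,B$ with $\|A\|\|B\|\le C$. It *factors through $E$ with constant $C$* if $T=BA$, where $A$ maps into $E$ and $\|A\|\|B\|\le C$.

In Sections 1 and 2, $1\le p<\infty$, $q$ is the conjugate index, and
$$F=\Big(\sum\ell_q^n\Big)_{\ell_1},\qquad L=F^*=\Big(\sum\ell_p^n\Big)_{\ell_\infty}.$$
We regard these as lattices of functions on a countable set. A weak\* continuous operator is called *normal*. For a function $w\ge0$ put $|z|_w=(\sum wz^2)^{1/2}$. We call $w$ a *weight* if $|z|_w\le\|z\|$ for all $z\in L$. Convex combinations of weights are weights.

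The following known results will be used.

**(F1)** If $p\geq2$ and $B:L\to\ell_2$ is normal, then there is a weight $w$ with $\|Bz\|\le K_G\|B\|\,|z|_w$ for all $z$. The same holds for any $\ell_\infty$ sum of finite dimensional $\ell_p$ spaces. For finitely supported $z$ this is the Grothendieck–Krivine inequality combined with Maurey's factorization for 2-convex lattices [LT2, 1.f.14 and 1.d]. It extends to all $z$ by normality.

**(F2)** There is a constant $K_0$ such that for $2\le q\le\infty$ every $S:\ell_q^n\to\ell_1$ factors through a Hilbert space with constant $K_0\|S\|$ [LP].

**(F3)** An infinite dimensional complemented subspace of $G_2$ is isomorphic to $D$ or $G_2$ ([BCLT]; see also [LLR], [LSZ]). The spaces $D$ and $G_2$ have unique normalized unconditional bases up to equivalence and permutation [LP], [BCLT].

**(F4)** If $E_1$ and $E_2$ have no isomorphic infinite dimensional subspaces, then a complemented subspace of $E_1\oplus E_2$ is isomorphic to $X_1\oplus X_2$ with $X_i$ complemented in $E_i$ ([EW], [LT1, 2.c.13]).

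**(F5)** Infinite dimensional complemented subspaces of $\ell_r$ are isomorphic to $\ell_r$. If $E$ is isomorphic to $(\sum E)_D$ and each of $X,E$ is isomorphic to a complemented subspace of the other, then $X$ is isomorphic to $E$ [P]. This applies to $E=D$, $G_r$ and $Z_r$.

Finally, suppose that $P$ is a projection onto $X$, that $S$ factors through $E$, and that $\|P-S\|<\|P\|^{-1}$. Then $PS$ is invertible on $X$, so $X$ is isomorphic to a complemented subspace of $E$.

## 1. Operators which do not preserve $\ell_p^k$

In this section $U:L\to\ell_p^n$ is a normal operator with $\|U\|\le1$, so that $U^*$ maps $\ell_q^n$ into $F$. We show that either $U$ preserves a large $\ell_p^k$, or $U$ satisfies an estimate whose form depends on whether $p<2$ or $p>2$. In both cases we will construct an operator with large trace and then apply the following weak form of restricted invertibility [BT].

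**Lemma 1.1.** *Let $\delta>0$ and $k\in\mathbb N$. If $N$ is large enough, then every operator $V$ on $\ell_p^N$ with $\|V\|\le1$ and $\operatorname{tr}V\ge2\delta N$ $(2/\delta)$-preserves $\ell_p^k$.*

*Proof.* At least $\delta N$ indices $a$ satisfy $v_{aa}\ge\delta$. Join two of them if $|v_{ab}|$ or $|v_{ba}|$ exceeds $\gamma=\delta/(2k)$. A column has at most $\gamma^{-p}$ entries of this size, so the graph has average degree at most $2\gamma^{-p}$. By Turán's theorem it has $k$ independent vertices once $\delta N\ge k(2\gamma^{-p}+1)$. The off-diagonal part of the corresponding $k\times k$ submatrix has norm at most $k\gamma=\delta/2$. Hence this submatrix has an inverse of norm at most $2/\delta$. ∎

For $p=1$ the next result is contained in the dichotomy theorem of [LOSZ], and the inductive construction of the lattice bound is taken from there.

**Proposition 1.2.** *Let $1\le p<2$ and $0<\epsilon<1$. There is a constant $C$, and for each $k$ a constant $M$, independent of $U$ and $n$, such that one of the following holds.*

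a) *$U$ $C$-preserves $\ell_p^k$.*

b) *There is $g\geq0$ in $\ell_p^n$ with $\|g\|\le M$ and $\|(|Uz|-g)^+\|\le\epsilon$ whenever $\|z\|\le1$.*

*Proof.* Suppose that b) fails with $M=N$, a large integer. Starting from $g_0=0$, we can choose $y_1,\dots,y_N\in U(B_L)$ so that $g_a=\max_{b\le a}|y_b|$ satisfies $\|g_a-g_{a-1}\|>\epsilon$. Then $\|g_N\|^p>N\epsilon^p$.

Partition $\{1,\dots,n\}$ into sets $A_a$ with $g_N=|y_a|$ on $A_a$. Let $u_a\in B_{\ell_q^n}$ be supported on $A_a$ and norm $y_a1_{A_a}$, and put $\phi_a=U^*u_a$. Then
$$\sum_a\|\phi_a\|\ge\sum_a\|y_a1_{A_a}\|\ge\sum_a\|y_a1_{A_a}\|^p>N\epsilon^p,\qquad \Big\|\sum_a\pm\phi_a\Big\|\le N^{1/q}.$$
By Khintchine's inequality, $\sigma=(\sum_a\phi_a^2)^{1/2}$ has norm at most $2N^{1/q}$ in $F$.

Define $\eta\in(0,1)$ by $\eta^{1-2/q}=\epsilon^p/4$. Let $E_a=\{|\phi_a|>\eta\sigma\}$ and $\rho_a=\phi_a1_{E_a^c}$. Pointwise we have $(\sum_a|\rho_a|^q)^{1/q}\le\eta^{1-2/q}\sigma$, with a maximum on the left if $q=\infty$. Hölder's inequality in each summand of $F$ gives
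$$\sum_a\|\rho_a\|\le N^{1/p}\eta^{1-2/q}\|\sigma\|\le N\epsilon^p/2 .$$
Hence there are $d_a\in B_L$, supported on $E_a$, with $\sum_a\langle\phi_a,d_a\rangle\ge N\epsilon^p/2$.

No point belongs to more than $\eta^{-2}$ of the sets $E_a$. Therefore the operator $A:\ell_p^N\to L$ given by $Ae_a=d_a$ has norm at most $\eta^{-2/q}\le\eta^{-1}$. The operator $By=(\langle u_a,y\rangle)_a$ has norm at most one. Lemma 1.1 applied to $\eta BUA$ yields a), with $C$ depending only on $\epsilon$ and $p$. ∎

For $p>2$ the formal identity from $\ell_2^n$ to $\ell_p^n$ shows that a lattice bound cannot be expected. We estimate $U$ by a weight on its domain instead. The argument is of the type introduced by Kadec and Pełczyński [KP].

**Proposition 1.3.** *Let $2<p<\infty$ and $0<\epsilon<1$. For each $k$ there is a constant $M$, independent of $U$ and $n$, such that one of the following holds.*

a) *$U$ $(8\epsilon^{-p})$-preserves $\ell_p^k$.*

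b) *There is a weight $w$ with $\|Uz\|\le\epsilon\|z\|+M|z|_w$ for all $z\in L$.*

*Proof.* Let $N$ be large and $\gamma=N^{-3}$. Suppose that b) fails for $M^2=2N^2K_G^2\gamma^{-p}$. Given at most $2N^2$ weights, apply this failure to their average. We obtain $z\in B_L$ with $\|Uz\|>\epsilon$ and $K_G^2|z|_w^2\le\gamma^p$ for each of the given weights.

We choose $z_1,\dots,z_N\in B_L$ inductively, with $\|Uz_a\|>\epsilon$. Write
$$y_a=Uz_a,\quad f_a=|y_a|^{p-1}\operatorname{sgn}y_a,\quad \phi_a=U^*f_a,\quad\lambda_a(i)=\|Q_i\phi_a\|.$$
Thus $\|f_a\|_q\le1$, $\langle f_a,y_a\rangle>\epsilon^p$ and $\sum_i\lambda_a(i)\le1$. We require that for all $b,c<a$,
$$\sum |y_b|^{p-2}y_a^2\le\gamma^p,\qquad \sum_i\lambda_c(i)\sum |Q_iz_b|^{p-2}(Q_iz_a)^2\le\gamma^p. \tag{1}$$
This is possible. By Hölder's inequality the second expression is $|z_a|_w^2$ for a weight $w$. The first is dominated by $K_G^2|z_a|_w^2$ for a weight $w$, by (F1) applied to $z\mapsto|y_b|^{(p-2)/2}Uz$.

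Put $m_{ab}(i)=\|Q_i(|z_a|\wedge|z_b|)\|$. Since $(s\wedge t)^p\le s^{p-2}t^2$, it follows from (1) that for $a\ne b$ and $c<\max\{a,b\}$,
$$\big\||y_a|\wedge|y_b|\big\|\le\gamma,\qquad\sum_i\lambda_c(i)m_{ab}(i)\le\gamma. \tag{2}$$
Let $d_a$ be the restriction of $z_a$ to the set where $|z_a|>|z_b|$ for all $b\neq a$. Let $u_a$ be the restriction of $f_a$ to the set where $|y_a|>|y_b|$ for all $b\ne a$. Both families are disjointly supported, and $\|f_a-u_a\|_q\le(N\gamma)^{p-1}\le N\gamma$.

Now let $\theta_a=(\lambda_a-\max_{c<a}\lambda_c)^+$, with $\theta_1=\lambda_1$. Then $\lambda_a\le\theta_a+\sum_{c<a}\lambda_c$, so by (2),
$$|\langle\phi_a,z_a-d_a\rangle|\le\sum_i\lambda_a(i)\min\Big\{1,\sum_{b\ne a}m_{ab}(i)\Big\}\le\|\theta_a\|_1+N^2\gamma .$$
Averaging over signs and using $q<2$, we have
$$\sum_a\|\theta_a\|_1=\sum_i\max_a\|Q_i\phi_a\|\le\mathbb E\Big\|\sum_a\pm\phi_a\Big\|\le\mathbb E\Big\|\sum_a\pm f_a\Big\|_q\le N^{1/q}.$$
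Consequently, for large $N$,
$$\sum_a\langle u_a,Ud_a\rangle\ge N\epsilon^p-N^{1/q}-N^3\gamma-N^2\gamma\ge N\epsilon^p/2 .$$
By disjointness, $Ae_a=d_a$ and $By=(\langle u_a,y\rangle)_a$ define contractions from $\ell_p^N$ to $L$ and from $\ell_p^n$ to $\ell_p^N$. Lemma 1.1 applied to $BUA$ gives a). ∎

## 2. Projections which factor through sums of Hilbert spaces

In this section $P\neq0$ is a normal projection on $L$ with range $X$, and $U_j=Q_jP:L\to\ell_p^j$ are its rows. We assume that

$(*)$ there is no $C$ such that for every $k$ some $U_j$ $C$-preserves $\ell_p^k$.

Then for each $\epsilon$, alternative b) of Proposition 1.2 or 1.3 holds for all of the operators $U_j/\|P\|$ with a single constant $M$. Our aim is to factor the rows uniformly through sums of Hilbert spaces. For $p<2$ one Hilbert space is enough.

**Proposition 2.1.** *If $1\le p<2$, then the $U_j$ factor through Hilbert spaces with uniformly bounded constants.*

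*Proof.* Write $P=R^*$, and let $Y=RF$. Proposition 1.2 gives $g_j\in\ell_p^j$ with $\sup_j\|g_j\|<\infty$ and $\|(|U_jz|-g_j)^+\|\le1/2$ for $z\in B_L$. Multiplication by $(g_j)$ is a bounded operator $\Delta:F\to\ell_1$. For $y\in Y$ and $z\in B_L$,
$$\langle y,z\rangle=\langle y,Pz\rangle=\sum_j\langle y_j,U_jz\rangle\le\|\Delta y\|+\tfrac12\|y\| .$$
Thus $\|y\|\le2\|\Delta y\|$ on $Y$.

Let $S_j$ be the restriction of $R$ to the $j$th summand of $F$, so that $S_j^*=U_j$. By (F2), $\Delta S_j=B_jA_j$, where $A_j$ maps into a Hilbert space and $\sup_j\|A_j\|\|B_j\|<\infty$. We may assume that $A_j$ is onto. Then $B_j$ takes its values in $\Delta Y$, and $S_j=(\Delta|_Y)^{-1}B_jA_j$. ∎

Now let $p>2$. Apply Proposition 1.3 for a sequence of values of $\epsilon$ tending to $0$, and form a convex combination of the resulting weights with coefficients $2^{-m}$. We obtain weights $w_j$, and for each $\epsilon>0$ a constant $M_1(\epsilon)$, such that
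$$\|U_jz\|\le\epsilon\|z\|+M_1(\epsilon)|z|_{w_j}\qquad(z\in L,\ j\in\mathbb N).$$
In particular $X$ embeds in an $\ell_\infty$ sum of Hilbert spaces. The difficulty is to find a projection there. On a single $L_p$ space one would change the density so that $P$ becomes bounded in the 2-norm as well [JJ]. Here one summand of $L$ may be read by many rows, each of which needs a different density. We therefore give each row its own copy of $L$.

Let $\mathbf L=\ell_\infty(L)$. For $\mathbf z=(z^j)\in\mathbf L$ put
$$\|\mathbf z\|=\sup_j\|z^j\|,\qquad[\mathbf z]=\sup_j|z^j|_{w_j}.$$
Let $d:L\to\mathbf L$ be the diagonal embedding, and define
$$R_0\mathbf z=P\big((U_jz^j)_j\big).$$
Then $R_0:\mathbf L\to X$ is normal and $R_0d$ is the identity on $X$. For each $\epsilon>0$ there is $M(\epsilon)\ge1$ with
$$\|R_0\mathbf z\|\le\epsilon\|\mathbf z\|+M(\epsilon)[\mathbf z]. \tag{3}$$

We want to remove the first term on the right. The tool is a splitting of the coordinates at a threshold, here for the ratio of two weights. Related splittings of vectors occur in [KP] and [A, Remark 1.4].

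**Lemma 2.2.** *Let $B:\mathbf L\to\ell_2$ be normal and $\delta>0$. There is a coordinate projection $\Theta$ on $\mathbf L$ such that for all $\mathbf z$,*
$$[(I-\Theta)\mathbf z]\le\delta\|\mathbf z\|,\qquad\|B\Theta\mathbf z\|\le K_G\delta^{-1}\|B\|\,[\mathbf z].$$

*Proof.* Apply (F1) to $\mathbf L$. Because $\mathbf L$ is an $\ell_\infty$ sum, we obtain weights $v_i$ on $L$ and numbers $\lambda_i\ge0$ with $\sum\lambda_i\le1$ and
$$\|B\mathbf z\|^2\le K_G^2\|B\|^2\sum_i\lambda_i|z^i|_{v_i}^2 .$$
Let $E_i=\{v_i\le\delta^{-2}w_i\}$ and $\Theta\mathbf z=(z^i1_{E_i})_i$. Then
$$|z^i1_{E_i}|_{v_i}\le\delta^{-1}|z^i|_{w_i},\qquad |z^i1_{E_i^c}|_{w_i}\le\delta|z^i|_{v_i}\le\delta\|z^i\|. \qquad ∎$$

We will improve a left inverse of $d$ repeatedly. To have a finite quantity with which to begin, we use norms like those of Rosenthal's space $X_p$ [R]:
$$[\mathbf z]_t=\max\{[\mathbf z],\,t\|\mathbf z\|\},\qquad0<t\le1 .$$

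**Proposition 2.3.** *If $2<p<\infty$, then there is a constant $C$ with the following property. For every $t\in(0,1]$ there is an operator $R:\mathbf L\to X$ such that $Rd$ is the identity on $X$ and $\|R\mathbf z\|\le C[\mathbf z]_t$ for all $\mathbf z$.*

*Proof.* Let $\kappa=\|R_0\|\ge1$ and $\alpha=1/(18\kappa^2)$. Choose $\delta\in(0,1]$ with $\delta M(\alpha/2)\le\alpha/2$, and put $\mu=K_G/\delta$. These constants do not depend on $t$. Fix $t$, and for an operator $R:\mathbf L\to X$ let $\omega(R)$ be its norm when $\mathbf L$ is given the norm $[\,\cdot\,]_t$.

Suppose that $R$ is normal. For each $j$ the operator $\mathbf z\mapsto w_j^{1/2}R\mathbf z$ into $\ell_2$ is normal and has norm at most $\|R\|$. Let $\Theta_j$ be the projection which Lemma 2.2 associates to it, and define a normal operator on $\mathbf L$ by
$$\widehat R\mathbf z=(R\Theta_j\mathbf z)_j .$$
We claim that
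$$\|\widehat R\mathbf z\|\le\omega(R)[\mathbf z]_t, \tag{4}$$
$$[\widehat R\mathbf z]_t\le\mu\|R\|\,[\mathbf z]_t, \tag{5}$$
$$\|\widehat R-dR\|\le\|R-R_0\|+\alpha. \tag{6}$$
Coordinate projections are contractive for both $\|\cdot\|$ and $[\,\cdot\,]$. This gives (4), and also $\|\widehat R\|\le\|R\|$. The second estimate of Lemma 2.2 gives $[\widehat R\mathbf z]\le\mu\|R\|[\mathbf z]$, and (5) follows. The first estimate of Lemma 2.2 and (3) give
$$\|R_0(I-\Theta_j)\|\le\alpha/2+\delta M(\alpha/2)\le\alpha .$$
Since $\|\widehat R-dR\|=\sup_j\|R(I-\Theta_j)\|$, this proves (6).

Let $\mathcal R$ be the set of normal operators $R:\mathbf L\to X$ such that $\|R\|\le4\kappa$ and $Rd$ is the identity on $X$. It contains $R_0$, and $\omega(R_0)\le\kappa/t$. Hence $\omega_0=\inf_{\mathcal R}\omega$ is finite. Given $R\in\mathcal R$, put
$$R_1=R\widehat{R_0},\qquad R_2=R_0\widehat{R_1}.$$
The first operation brings $R$ close to $R_0$ while multiplying $\omega$ by at most a fixed factor. The second reduces $\omega$.

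Since $RdR_0=R_0$, inequalities (5) and (6) give
$$\omega(R_1)\le\mu\kappa\,\omega(R),\qquad\|R_1-R_0\|=\|R(\widehat{R_0}-dR_0)\|\le4\kappa\alpha .$$
In particular $\|R_1\|\le2\kappa$. Since $R_0dR_1=R_1$, inequality (6) also gives
$$\|R_2-R_1\|=\|R_0(\widehat{R_1}-dR_1)\|\le\kappa(4\kappa\alpha+\alpha).$$
Thus $\|R_2-R_0\|\le9\kappa^2\alpha=1/2$.

Now use (3) with $\epsilon=1/(4\mu\kappa)$, followed by (4) and (5):
$$\omega(R_2)\le\epsilon\,\omega(R_1)+M(\epsilon)\mu\|R_1\|\le\tfrac14\omega(R)+C_0,\qquad C_0=2\kappa\mu M(\epsilon).$$
The restriction of $R_2d$ to $X$ is within $1/2$ of the identity. Therefore
$$R_3=(R_2d|_X)^{-1}R_2=\sum_{m\geq0}(I-R_2d)^mR_2$$
is normal, $R_3d$ is the identity on $X$, and $\|R_3\|\le2\kappa+1$. So $R_3\in\mathcal R$ and $\omega(R_3)\le\frac12\omega(R)+2C_0$.

Taking the infimum over $R$, we get $\omega_0\le4C_0$. As $C_0$ is independent of $t$, we may take $C=5C_0$. ∎

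**Theorem 2.4.** *Let $1\le p<\infty$, and let $P$ be a normal projection on $L$ which satisfies $(*)$. Then there is a constant $C$ such that each operator $U_j\Pi_n$ factors with constant $C$ through a finite $\ell_\infty$ sum of finite dimensional Hilbert spaces.*

*Proof.* This is trivial for $p=2$, and for $p<2$ it follows from Proposition 2.1. Let $p>2$ and $E=P\Pi_nL$. It suffices to factor the inclusion of $E$ into $X$.

Fix a Euclidean norm $e\le\|\cdot\|$ on $E$. The quadratic forms $|\cdot|_{w_i}^2$ on $E$ form a bounded set in a finite dimensional space. Choose a finite net in this set which approximates each form within $e^2$, and add $e^2$ to each member of the net. We obtain Euclidean norms $h_1,\dots,h_m\le\sqrt2\|\cdot\|$ on $E$, and indices $s(i)$, such that $|x|_{w_i}\le h_{s(i)}(x)$ for $x\in E$ and all $i$.

Let $W=(\sum_{s\le m}(E,h_s))_{\ell_\infty}$. The diagonal map $A:E\to W$ has norm at most $\sqrt2$. Define $J:W\to\mathbf L$ by $J(x_1,\dots,x_m)=(x_{s(i)})_i$. If $t$ is small enough, then $J$ is a contraction into $(\mathbf L,[\,\cdot\,]_t)$. Take $R$ from Proposition 2.3 for this $t$. Then $RJ$ has norm at most the constant of that proposition, and $RJA$ is the inclusion. ∎

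## 3. Complemented subspaces of $G_r$

We now return to the spaces of the introduction and show that the two alternatives for the rows of a projection determine its range. The passage from rows to the whole operator is the one used in [LLR] and [LOSZ].

**Lemma 3.1.** *Let $P_0$ be a projection on $G_r$ with range $X$. If there is a $C$ such that $P_0$ $C$-preserves $\ell_r^k$ for every $k$, then $X$ is isomorphic to $G_r$.*

*Proof.* After enlarging $C$, we have for each $N$ operators $A:\ell_r^N\to X$ and $B:G_r\to\ell_r^N$ with $BA=I$, $\|A\|\le1$ and $\|B\|\le C$.

Fix $k,n$ and $\epsilon$. If $N$ is large, then $2k$ of the vectors $\Pi_nAe_a$ are within $\epsilon/k$ of each other. Group their indices into $k$ pairs. The corresponding vectors $2^{-1/r}(e_a-e_b)$ span an isometric, contractively complemented copy of $\ell_r^k$, on which $\Pi_nA$ has norm at most $\epsilon$.

We can therefore choose inductively integers $0=n_0<n_1<\cdots$ and operators $A_k:\ell_r^k\to X$, $B_k:G_r\to\ell_r^k$ with $B_kA_k=I$, $\|A_k\|\le1$, $\|B_k\|\le C$ and
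$$\sum_k\|A_k-\Gamma_kA_k\|<\frac1{2C},\qquad\Gamma_k=\Pi_{n_k}-\Pi_{n_{k-1}}.$$
The maps $A'(u_k)=\sum A_ku_k$ and $B'x=(B_k\Gamma_kx)_k$ are bounded on $G_r$. The range of $A'$ lies in $X$, and $\|B'A'-I\|<1$. Thus $X$ contains a complemented copy of $G_r$, and (F5) applies. ∎

**Proposition 3.2.** *A complemented subspace $X$ of $G_r$ is either isomorphic to $G_r$ or isomorphic to a complemented subspace of $G_2$.*

*Proof.* Let $P_0\ne0$ be a projection onto $X$. If $D=c_0$, take $p=r$ and $P=P_0^{**}$. If $D=\ell_1$, take $q=r$ and $P=P_0^*$. In both cases $1\le p<\infty$ and $P$ is a normal projection on $L$. Each row $U_j$ is normal and of finite rank, so $\|U_j(I-\Pi_n)\|\to0$ as $n\to\infty$.

Suppose that $(*)$ fails. In a factorization $BU_jA=I$ we may replace $A$ by $\Pi_nA$ for a large $n$, at the cost of a factor 2 in the constant. Taking adjoints if $D=\ell_1$, we see that $P_0$ preserves the spaces $\ell_r^k$ uniformly. Hence $X$ is isomorphic to $G_r$ by Lemma 3.1.

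Suppose that $(*)$ holds, and let $\epsilon>0$. Choose $n_j$ with $\|U_j(I-\Pi_{n_j})\|\le\epsilon$. By Theorem 2.4 we can write $U_j\Pi_{n_j}=B_jA_j$, where the factorization is through a finite $\ell_\infty$ sum $W_j$ of finite dimensional Hilbert spaces and $A_j$, $B_j$ are uniformly bounded.

If $D=\ell_1$, then
$$Sy=\sum_j\Pi_{n_j}P_0Q_jy=\sum_j\Pi_{n_j}A_j^*B_j^*y_j$$
factors through $(\sum W_j^*)_{\ell_1}$, and $\|S-P_0\|\le\epsilon$.

If $D=c_0$, then $\|U_j\Pi_m\|\to0$ as $j\to\infty$ for each $m$. Choose integers $m_j\ge0$ tending to infinity so slowly that $\|U_j\Pi_{m_j}\|\le\epsilon$ for all $j$. Then
$$Sx=\big(B_jA_j(I-\Pi_{m_j})x\big)_j$$
factors through $(\sum W_j)_{c_0}$, and $\|S-P_0\|\le2\epsilon$.

In either case the intermediate space is a $D$ sum of finite dimensional Hilbert spaces, so it is isomorphic to a complemented subspace of $G_2$. Taking $\epsilon$ small completes the proof. ∎

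For $1<r<\infty$ the Rademacher projections show that $G_2$ is isomorphic to a complemented subspace of $G_r$. This is not so at the endpoints. That fact can also be deduced from [BCLT], but the direct proof is short.

**Lemma 3.3.** *Neither $(\sum\ell_\infty^n)_{\ell_1}$ nor $(\sum\ell_1^n)_{c_0}$ contains uniformly complemented copies of the spaces $\ell_2^n$.*

*Proof.* By duality it is enough to consider the first space. Let $A$ and $B$ be contractions from $\ell_2^n$ into it and from it into $\ell_2^n$. Write $Ah=(\langle a_{it},h\rangle)_{i,t}$ and $b_{it}=Be_{it}$. Then
$$\sum_i\max_t|\langle a_{it},h\rangle|\le\|h\|,\qquad\sup_i\sum_t|\langle b_{it},h\rangle|\le\|h\| .$$
Let $g$ be a standard Gaussian vector, and put $s_i=\mathbb E\max_t|\langle a_{it},g\rangle|$. Taking expectations, we get
$$\sum_is_i\le\sqrt n,\qquad\|a_{it}\|\le2s_i,\qquad\sum_t\|b_{it}\|\le2\sqrt n .$$
By Sudakov's inequality [Pi, Chapter 5], the set $\{a_{it}\}_t$ contains an $\epsilon s_i$-net whose cardinality is at most a number $N(\epsilon)$ depending only on $\epsilon$. Replacing each $a_{it}$ by a nearest point of the net gives
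$$\operatorname{tr}BA=\sum_{i,t}\langle a_{it},b_{it}\rangle\le\sum_i\big(2\epsilon s_i\sqrt n+2N(\epsilon)s_i\big)\le2\epsilon n+2N(\epsilon)\sqrt n .$$
Thus $\operatorname{tr}BA=o(n)$, uniformly in $A$ and $B$. ∎

**Theorem 3.4.** *Up to isomorphism the infinite dimensional complemented subspaces of $G_r$ are $D$, $G_r$ and, when $1<r<\infty$, $G_2$. There are exactly three if $r\neq1,2,\infty$, and exactly two otherwise.*

*Proof.* The list follows from Proposition 3.2, (F3) and Lemma 3.3. Any $m^2$ elements of the natural basis of $G_2$ include $m$ which are equivalent, with constant one, to the first $m$ unit vectors of $\ell_2$ or of $D$. Hence for $r\ne2$ no two of the natural bases of $D$, $G_2$ and $G_r$ are permutatively equivalent. By the uniqueness statement in (F3), no two of these spaces are isomorphic. ∎

## 4. Complemented subspaces of $Z_r$

In this section we reduce the problem for $Z_r$ to Theorem 3.4. We first record a consequence of Pitt's theorem.

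- If $D=c_0$, then $\|S(I-\Pi_n)\|\to0$ for every operator $S:Z_r\to\ell_r$.
- If $D=\ell_1$, then $\|(I-\Pi_n)S\|\to0$ for every operator $S:\ell_r\to Z_r$.

Otherwise vectors, respectively functionals, supported on successive sets of summands would give a non-compact operator from $c_0$ to $\ell_r$, respectively from $\ell_r$ to $\ell_1$. We will refer to these as the *tail estimates*.

The next proof uses the usual diagonalization for matrix spaces; compare [CKL]. Let $\Lambda_m$ be the projection of $Z_r$ which keeps the first $m$ coordinates in every summand.

**Proposition 4.1.** *If $T$ is an operator on $Z_r$, then either the identity of $Z_r$ factors through $T$, or $T$ is a norm limit of operators which factor through $\ell_r\oplus G_r$.*

*Proof.* For $n<n'$ write $\Gamma=\Pi_{n'}-\Pi_n$, and put
$$\tau=\inf_n\ \sup_{n'>n}\ \lim_m\|(I-\Lambda_m)\Gamma T\Gamma(I-\Lambda_m)\| .$$

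Suppose first that $\tau=0$. Given $\epsilon$, fix $n$ for which the supremum is less than $\epsilon$, and let $T_n=(I-\Pi_n)T(I-\Pi_n)$. Then $T-T_n$ factors through $\ell_r$. Fix $j>n$.

If $D=c_0$, the tail estimate gives $n'\ge j$ with $\|Q_jT_n(I-\Pi_{n'})\|<\epsilon$. Choose $m$ with $\|(I-\Lambda_m)\Gamma T\Gamma(I-\Lambda_m)\|<\epsilon$. The operator $Q_jT\Gamma\Lambda_m$ has finite rank, so for a large $m_j\ge m$,
$$\|(I-\Lambda_{m_j})Q_jT_n\|<3\epsilon .$$

If $D=\ell_1$, choose $n'\ge j$ with $\|(I-\Pi_{n'})T_nQ_j\|<\epsilon$, and choose $m$ as before. The operator $\Lambda_m\Gamma TQ_j$ has finite rank and the basis of $\ell_r$ is shrinking. So for a large $m_j\ge m$,
$$\|T_nQ_j(I-\Lambda_{m_j})\|<3\epsilon .$$

The range of the projection $\Lambda=\sum_{j>n}\Lambda_{m_j}Q_j$ is isomorphic to a complemented subspace of $G_r$. The operator $T_n$ is within $3\epsilon$ of $\Lambda T_n$ in the first case, and of $T_n\Lambda$ in the second. This gives the second alternative.

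Now suppose that $\tau>4\delta>0$. There are successive finite intervals $I_1<I_2<\cdots$ with the following property. For each $k$ there are finitely supported $x_{k,a}\in B_{Z_r}$ and $f_{k,a}\in B_{Z_r^*}$, $a\in\mathbb N$, which live on the summands in $I_k$, use successive sets of inner coordinates as $a$ increases, and satisfy $f_{k,a}(Tx_{k,a})>4\delta$. In particular $f_{k,a}\to0$ weak\* as $a\to\infty$.

Fix $k$. Pass to a subsequence for which $Tx_{k,a}$ converges coordinatewise and $|f_{k,a+1}(Tx_{k,a})|<2\delta$. Replace $x_{k,a}$ by $(x_{k,2a}-x_{k,2a-1})/2$, and $f_{k,a}$ by $f_{k,2a}$. Now $f_{k,a}(Tx_{k,a})>\delta$, and $Tx_{k,a}\to0$ coordinatewise.

Since $I_k$ is finite, we can pass to a further subsequence for which the vectors $(\|Q_ix_{k,a}\|)_{i\in I_k}$ and $(\|f_{k,a}Q_i\|)_{i\in I_k}$ are dominated by fixed vectors of norm at most 2 in $D$ and $D^*$ respectively. Disjointness then gives
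$$\Big\|\sum_at_ax_{k,a}\Big\|\le2\|t\|_r,\qquad\|(f_{k,a}(y))_a\|_r\le2\Big\|\sum_{i\in I_k}Q_iy\Big\| . \tag{7}$$

For fixed $k,l,b$, both $f_{k,a}(Tx_{l,b})$ and $f_{l,b}(Tx_{k,a})$ tend to zero as $a\to\infty$. We choose one pair at a time, returning to each $k$ infinitely often. In this way we obtain subsequences such that, after relabelling,
$$\sum_{(k,a)\ne(l,b)}|f_{k,a}(Tx_{l,b})|<\delta/2 .$$
By (7), $Ae_{k,a}=x_{k,a}$ and $By=(f_{k,a}(y))_{k,a}$ define bounded operators on $Z_r$. The operator $BTA$ is within $\delta/2$ of a diagonal operator with entries greater than $\delta$, so it is invertible. ∎

**Theorem 4.2.** *Let $D$ be $c_0$ or $\ell_1$, let $1\le r\le\infty$, and suppose that $\ell_r\ne D$. Up to isomorphism the infinite dimensional complemented subspaces of $Z_r=(\sum\ell_r)_D$ are*
$$D,\qquad\ell_r,\qquad D\oplus\ell_r,\qquad G_r,\qquad G_r\oplus\ell_r,\qquad Z_r,$$
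*and, when $1<r<\infty$,*
$$G_2,\qquad G_2\oplus\ell_r .$$
*There are exactly eight if $r\ne1,2,\infty$, and exactly six otherwise.*

*Proof.* Each of the listed spaces is isomorphic to a complemented subspace of $Z_r$. Each is also isomorphic to its sum with any finite dimensional space.

Let $X$ be the range of a projection on $Z_r$, and apply Proposition 4.1 to that projection. In the first case $X$ contains a complemented copy of $Z_r$, so it is isomorphic to $Z_r$ by (F5). In the second case $X$ is isomorphic to a complemented subspace of $\ell_r\oplus G_r$. Every infinite dimensional subspace of $G_r$ contains $D$, while $\ell_r$ does not. Hence (F4), (F5) and Theorem 3.4 show that $X$ is finite dimensional or appears in the list.

It remains to distinguish the spaces. Let $E$ and $E'$ be among the spaces of Theorem 3.4. These do not contain $\ell_r$, and $\ell_r$ is the only space in the list which does not contain $D$. If $E\oplus\ell_r$ is isomorphic to $E'\oplus\ell_r$, then (F4) shows that each of $E,E'$ is isomorphic to a complemented subspace of the other. So they are isomorphic by (F5).

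Finally, suppose that $Z_r$ is isomorphic to $E\oplus\ell_r$. Then its identity is $S+S'$, where $S$ factors through $\ell_r$ and $S'$ factors through $E$. By the tail estimates, $\|(I-\Pi_n)S(I-\Pi_n)\|<1/2$ for some $n$. Hence $S'$ is an isomorphism on $(I-\Pi_n)Z_r$. This embeds $\ell_r$ in $E$, which is impossible. ∎

**Remark 4.3.** Every complemented subspace of $Z_r$ thus has an unconditional basis. For $c_0(\ell_1)$ and $\ell_1(c_0)$ this means that the classification in [BCLT] holds with no assumption on the complemented subspace. Since $c_0(\ell_1)$ is isometric to the space of compact operators on $c_0$, the theorem also lists the complemented subspaces of that space.
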